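\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\e}{\epsilon}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Effective Dirichlet Data and Fatou's Theorem]{Effective Dirichlet Data and Fatou's Theorem for Fully Nonlinear Elliptic Equations}
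\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A uniformly elliptic, positively homogeneous equation turns rapidly oscillating periodic Dirichlet data into an effective datum, the tail of a corrector in a half-space. We prove that the effective datum depends linearly on the data only if the equation is linear. For equations $F(D^2u)=0$ in a bounded $C^2$ domain, we then show that the difference between the tail and the mean governs the boundary behavior of bounded solutions. First, no nonlinear equation has a boundary Alexandrov--Bakelman--Pucci estimate: each has a nonzero bounded solution that vanishes on the boundary outside a compact set of dimension less than $n-1$. Second, Fatou's theorem holds if and only if this difference never changes sign. We need no convexity or smoothness of $F$ and no bound on $\Lambda/\lambda$.
\end{abstract}

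\section{Introduction}\label{sec-intro}

Let $D\subset\R^n$, $n\ge2$, be a bounded $C^2$ domain with inner unit normal $\nu(x)$. Our starting point is the problem
\begin{equation}\label{eq-main}\tag{$P_\e$}
\begin{cases}
F\left(D^2u_\e,\frac x\e\right)=0&\text{ in }D,\\
u_\e=g\left(\frac x\e\right)&\text{ on }\partial D,
\end{cases}
\end{equation}
where $F(M,y)$ and the continuous function $g(y)$ are $\Z^n$-periodic in $y$. Solutions are understood in the viscosity sense, and $F$ has the following properties.
\begin{enumerate}
\item (Uniform ellipticity) $\lambda\tr P\le F(M+P,y)-F(M,y)\le\Lambda\tr P$ for $P\ge0$, where $0<\lambda\le\Lambda$.
\item (Positive homogeneity) $F(tM,y)=tF(M,y)$ for $t>0$.
\item (Continuity) $|F(M,y)-F(M,z)|\le C\|M\|\,|y-z|$.
\end{enumerate}
We call $F(\cdot,y)$ \emph{linear} if its zero set is a hyperplane in the space of symmetric matrices. The equation is then equivalent to a linear one.

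Suppose that $\nu$ is an irrational direction, that is, $\nu\notin\R\Z^n$. The bounded solution of $F(D^2w,y)=0$ in $H_\nu=\{y\cdot\nu>0\}$ with boundary values $g$ tends uniformly to a constant $\overline g(\nu)$ as $y\cdot\nu\to\infty$; see \cite{LY} and \cite[Theorem 1.2]{F}. If few points of $\partial D$ have a rational normal, $u_\e$ converges to the solution of an effective equation $\overline F(D^2\overline u)=0$ with the boundary values $\overline g(\nu(x))$. These values are prescribed only outside an exceptional set, and they may be discontinuous.

For the Laplacian, the Poisson integral shows that $\overline g$ is the mean $\av g$ and that boundary sets of measure zero play no role. Lee and Yoo \cite{LY} asked how much of this survives when there is no integral representation. They left open whether $\overline g=\av g$ in general, and even whether finite sets can always be ignored. Feldman \cite{F} showed that sets of small Hausdorff dimension can be ignored and gave an example in which $\overline g$ is not linear in $g$. He also related the problem to the open question of a boundary Alexandrov--Bakelman--Pucci (ABP) estimate, which would control interior values by an integral norm of the boundary data. We determine exactly which operators have these properties.

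\begin{theorem}\label{thm-1}
Fix an irrational direction $\nu$. The map $g\mapsto\overline g(\nu)$ is linear if and only if $F(\cdot,y)$ is linear for every $y$. If $F$ does not depend on $y$, then $\overline g(\nu)=\av g$ for all $g$ if and only if $F$ is linear.
\end{theorem}

The other two theorems concern the equation
\begin{equation}\label{eq-F}
F(D^2u)=0,
\end{equation}
where $F$ satisfies (1) and (2). This class includes all the effective operators $\overline F$ \cite{E}.

\begin{definition}\label{def-N}
Let $\nu\in S^{n-1}$, and let $\psi\in C(\partial H_\nu)$ be periodic with respect to a lattice of rank $n-1$ in $\partial H_\nu$. The \emph{tail} $\mu_\nu(\psi)$ is the limit, as $x\cdot\nu\to\infty$, of the bounded solution of \eqref{eq-F} in $H_\nu$ with boundary values $\psi$. We denote by $\cN_+$ the set of all $\nu$ such that $\mu_\nu(\psi)>\av\psi$ for some such $\psi$. We define $\cN_-$ in the same way, with the opposite inequality.
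\end{definition}

\begin{theorem}\label{thm-2}
Suppose that $F$ is not linear. Every nonempty relatively open subset of $\partial D$ contains a compact set $E$ of Hausdorff dimension less than $n-1$ with the following property. There is a bounded solution $u\not\equiv0$ of \eqref{eq-F} in $D$ that tends to zero at every point of $\partial D\setminus E$.

Moreover, $u$ is the locally uniform limit of solutions with continuous boundary values $g_k$, where $|g_k|\le1$ and $\cH^{n-1}(\supp g_k)\to0$.
\end{theorem}

Thus \eqref{eq-F} has a boundary ABP estimate, in some $L^p(\partial D)$ with $p<\infty$ and with some modulus, exactly when it is linear. The same is true of the comparison principle for boundary values that are ordered almost everywhere.

Although boundary values almost everywhere never determine the solutions of a nonlinear equation, they may still exist. The tail tells us when they do.

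\begin{theorem}\label{thm-3}
The following are equivalent.
\begin{enumerate}
\item[(a)] Every bounded solution of \eqref{eq-F} in $D$ has a nontangential limit at $\cH^{n-1}$-almost every point of $\partial D$.
\item[(b)] One of the sets $\cN_+$ and $\cN_-$ is empty.
\end{enumerate}
If (b) fails, then $\{z\in\partial D:\nu(z)\in\cN_+\cap\cN_-\}$ is nonempty and relatively open. For each compact subset $\Sigma$ of this set, there is a solution $0\le u\le1$ in $D$ such that
\begin{equation}\label{eq-osc}
\liminf_{t\to0}u(z+t\nu(z))=0,\qquad\limsup_{t\to0}u(z+t\nu(z))=1
\end{equation}
for all $z\in\Sigma$ outside a set of Hausdorff dimension less than $n-1$.
\end{theorem}

In particular, the validity of Fatou's theorem does not depend on $D$.

\begin{cor}\label{cor-odd}
Suppose that $F(-M)=-F(M)$ and that $F$ is not linear. Then some bounded solution in $D$ has normal limits only on a set of Hausdorff dimension less than $n-1$.
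\end{cor}

\begin{remark}
The corollary applies, for instance, to $\Delta u+\lambda_{\min}(D^2u)+\lambda_{\max}(D^2u)=0$ for $n\ge3$. At the other extreme, convex and concave operators satisfy (b). Their solutions are super- or subsolutions of a fixed linear equation, so that (a) is then a variant of Littlewood's theorem \cite{Li}. Example \ref{ex} shows that (b) can also hold when no such linear inequality is available. We do not know an algebraic form of (b).
\end{remark}

Section \ref{sec-vis} collects the tools we need. In Section \ref{sec-half} we show that if every tail equals the mean, then certain two-dimensional sections of $\{F=0\}$ solve the maximal surface equation and so are planes. In Section \ref{sec-small} we use a tail above the mean to move boundary data onto a small set. In Section \ref{sec-sign} we derive a square function estimate from (b) and use it to pass from half-spaces to curved boundaries. The theorems are proved in Section \ref{sec-proof}.

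The half-space problem for \eqref{eq-main} was studied in \cite{BM}, the discontinuities of $\overline g$ in \cite{FK}, and random data in \cite{FKS}. The boundary ABP question is discussed in \cite{F,FK,FKS}. Linear operators with rough coefficients can have singular harmonic measure \cite{CFK,Wu}. As recalled in \cite{FKS}, this obstructs an estimate that is uniform over an ellipticity class, but it does not decide the question for a given $F$.

The closest precedent is Wolff's counterexample to Fatou's theorem for the $p$-Laplacian \cite{Wo}, which was extended in \cite{Le,LMW,ALV1,ALV2}. It was Wolff's idea to superpose, at lacunary frequencies, a periodic solution whose tail differs from its mean. Section \ref{sec-small} and the construction of \eqref{eq-osc} adapt that idea, in the form of a Riesz product. What we add is that such a periodic solution exists for every nonlinear $F$, and that tails on both sides of the mean are the only obstruction to Fatou's theorem.

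\section{Basic Facts on Viscosity Solutions}\label{sec-vis}

From now on $F$ is independent of $y$, except in the proof of Theorem \ref{thm-1}. We put $d=n-1$, write $x=(x',t)\in\R^d\times\R$, and let $H=H_{e_n}$. The Pucci operators with constants $\lambda,\Lambda$ are denoted by $\cM^\pm$.

We use the following facts from \cite{CC}. If $u$ is a subsolution and $w$ is a supersolution of \eqref{eq-F}, then $\cM^+(D^2(u-w))\ge0$ (we may decrease $\lambda$ if necessary). Solutions and their differences satisfy the Harnack inequality, the interior H\"older estimate, the strong maximum principle and Hopf's lemma. Solutions satisfy the interior $C^{1,\alpha}$ estimate. Solutions of Pucci equations with a smooth right-hand side are of class $C^2$.

The dual operator $\widetilde F(M)=-F(-M)$ also satisfies (1) and (2). Passing to $\widetilde F$ changes $u$ into $-u$ and interchanges $\cN_+$ and $\cN_-$.

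\begin{lemma}\label{lem-barrier}
Let $\delta=\lambda/(32n\Lambda)$ and $|e|=1$, and let $U$ be an open subset of the cone $\{(x-z)\cdot e\ge-\delta|x-z|\}$. Suppose that $w$ is bounded above and $\cM^+(D^2w)\ge0$ in $U$. If $w\le a+b|x-z|^{1/2}$ on $\partial U$, where $b\ge0$, then $w\le a+Cb|x-z|^{1/2}$ in $U$.
\end{lemma}

\begin{proof}
Take $z=0$ and $q=x\cdot e+2\delta|x|$. In the cone we have $\delta|x|\le q\le2|x|$ and
\[
4q^{3/2}\cM^+(D^2q^{1/2})\le8n\Lambda\delta-\lambda(1-2\delta)^2<0 .
\]
Compare $w$ with $a+(b\delta^{-1/2}+\sigma)q^{1/2}$ and let $\sigma\to0$.
\end{proof}

We write $u[g]$ for the solution in $D$ with continuous boundary values $g$. We write $v[f]$ for the bounded solution in a half-space with bounded continuous boundary values $f$. It exists as a limit of solutions in half-balls, and it is unique by Lemma \ref{lem-barrier}. Near each $z\in\partial D$, in a ball of fixed radius, $D$ lies in a cone as in the lemma. Together with the maximum principle, this gives
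\begin{equation}\label{eq-stab}
f-g\le a+b|x-z|^{1/2}\text{ on }\partial D\ \Longrightarrow\ u[f]-u[g]\le a+C_Db|x-z|^{1/2}\text{ in }D .
\end{equation}
The same holds for $v[\,\cdot\,]$. We also use the following local form. If $\cM^+(D^2w)\ge0$ and $w\le1$ in a half-ball $B_R^+(z)$, and $w\le0$ on its flat boundary, then
\begin{equation}\label{eq-loc}
w(x)\le C(|x-z|/R)^{1/2}.
\end{equation}

These bounds and the interior estimates give a \emph{compactness principle}. Consider uniformly bounded solutions in a half-space, or in dilations of $D$ that converge to a half-space. If their operators converge locally uniformly to $F$, and their boundary values converge locally uniformly to $f$, then the solutions converge locally uniformly to $v[f]$.

\begin{theorem}[{\cite[Theorem 1.2]{SS}}]\label{thm-SS}
Let $v$ be a solution in $B_1^+$ whose restriction $f$ to the flat boundary is of class $C^3$. There is a quadratic polynomial $P$ with $F(D^2P)=0$ such that
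\[
|v(x)-P(x)|\le C(\|v\|_{L^\infty}+\|f\|_{C^3})|x|^{2+\alpha}\quad\text{in }B_1^+,
\]
where $\alpha>0$ and $C$ depend only on $n,\lambda,\Lambda$.
\end{theorem}

It follows that $P$ depends continuously on $v$ in the uniform norm, as long as $\|f\|_{C^3}$ stays bounded.

\section{Periodic Correctors in a Half-space}\label{sec-half}

In this section we take $\nu=e_n$, fix a lattice $\Gamma\subset\R^d$ of rank $d$, and write $\mu=\mu_{e_n}$.

\begin{lemma}\label{lem-tail}
For continuous $\Gamma$-periodic $\psi$ the tail exists, and for all $t>0$
\begin{equation}\label{eq-tail}
\min v[\psi](\cdot,t)\le\mu(\psi)\le\max v[\psi](\cdot,t),\qquad|v[\psi](\cdot,t)-\mu(\psi)|\le\frac{C_\Gamma\|\psi\|_\infty}{t}.
\end{equation}
The tail is monotone and translation invariant in $\psi$, and $\mu(a\psi+b)=a\mu(\psi)+b$ for $a\ge0$. It is continuous in $\psi$ and in $F$. The sets $\cN_\pm$ are open.
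\end{lemma}

\begin{proof}
The solution $v[\psi]$ is periodic. Its maximum on the level $t$ is nonincreasing and its minimum is nondecreasing, by Lemma \ref{lem-barrier}. Their difference is at most $C_\Gamma\|\psi\|_\infty/t$ by the gradient estimate. This proves \eqref{eq-tail}. The remaining properties of $\mu$ follow from comparison, \eqref{eq-tail} and the compactness principle. A small rotation of $\nu$ and $\psi$ amounts to a small change of $F$, so $\cN_\pm$ are open.
\end{proof}

The goal of this section is the following.

\begin{prop}\label{prop-rigid}
Suppose that
\begin{equation}\label{eq-P}
\mu(\psi)=\av\psi\quad\text{for all continuous $\Gamma$-periodic }\psi .
\end{equation}
Then $F$ is linear. Consequently, $\cN_+\cup\cN_-=S^{n-1}$ for every nonlinear $F$.
\end{prop}

Write a symmetric matrix in blocks as $M=\left(\begin{smallmatrix}S&p\\p^T&M_{nn}\end{smallmatrix}\right)$. There is a unique number $s(M)$ with $F(M-s(M)e_n\otimes e_n)=0$. The function $s$ has the same sign as $F$. It satisfies (2), and it satisfies (1) with the constants $\lambda/\Lambda$ and $\Lambda/\lambda$. Replacing $F$ by $s$ and renaming the constants, we assume in this section that
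\[
F(M)=M_{nn}-G(S,p),
\]
where $G$ is Lipschitz and $G(0)=0$. We have to show that $G$ is linear.

We first show that every zero of $F$ is the Hessian of a bounded solution at a boundary point.

\begin{lemma}\label{lem-hess}
If $F(M)=0$, there are a bounded smooth function $f$ and an affine function $l$ such that $v[f]=l+\frac12Mx\cdot x+O(|x|^{2+\alpha})$ near the origin.
\end{lemma}

\begin{proof}
Let $S$ be the tangential block of $M$, and let $f_0\in C_c^\infty(\R^d)$ equal $\frac12Sx'\cdot x'$ near $0$. Let $\Phi\not\equiv0$ be a smooth convex radial function on $\R^d$ that vanishes near $0$ and has bounded gradient. For $\theta\in\R^d$ and $\sigma\ge0$, apply Theorem \ref{thm-SS} to $v[\sigma f_0+\theta\cdot D\Phi]$. The resulting Hessian is a zero of $F$ with tangential block $\sigma S$. Its mixed block $p(\theta,\sigma)$ is continuous and positively homogeneous of degree one in $(\theta,\sigma)$. It suffices to show that $p(\cdot,1)$ maps onto $\R^d$.

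Fix $|\theta|=1$, and put $v=v[\theta\cdot D\Phi]$ and $w_h=h^{-1}(v(x'+h\theta,t)-v(x',t))$. The function $D^2\Phi\,\theta\cdot\theta$ is nonnegative and not identically zero. So for small $h>0$, the boundary values of $w_h$ lie above a fixed nonzero bump $\phi\ge0$. Since $\cM^-(D^2w_h)\le0$, the function $w_h$ lies above the bounded solution of $\cM^-(D^2w)=0$ with boundary values $\phi$. Hopf's lemma gives $w_h(0,t)\ge ct$ for small $t$, with $c>0$ independent of $h$. Taking $h=t$, we get
\[
ct^2\le v(t\theta,t)-v(0,t)=t^2\,p(\theta,0)\cdot\theta+O(t^{2+\alpha}).
\]
Hence $p(\theta,0)\cdot\theta>0$ on the unit sphere. By continuity and homogeneity, $p(\theta,1)\cdot\theta\ge c'|\theta|^2$ for large $|\theta|$, with $c'>0$. Brouwer's theorem now shows that $p(\cdot,1)$ is onto.
\end{proof}

Next we transfer \eqref{eq-P} to perturbations of quadratic solutions. The first step is in the spirit of \cite{CT}.

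\begin{lemma}\label{lem-mean}
Assume \eqref{eq-P}, and let $F(M)=0$. Let $W(x)=w(\xi\cdot x',t)$, where $\xi\in\R^d$ is a unit vector and $w$ is smooth, bounded and periodic in its first variable. If $F(M+D^2W)\ge0$ in $H$, then $\av{w(\cdot,1)}\le\av{w(\cdot,0)}$.
\end{lemma}

\begin{proof}
We claim that for bounded continuous $f$ and $0\le\phi\in C_c(\R^d)$,
\begin{equation}\label{eq-mass}
\int_{\R^d}\big(v[f+\phi]-v[f]\big)(x',t)\,dx'\le\int_{\R^d}\phi\qquad(t>0).
\end{equation}
By scaling, \eqref{eq-P} holds for every lattice $L\Gamma$. The restriction of a periodic solution to any level has the same tail as its boundary values, so the mean of the solution is the same on all levels. Cut off $f$ inside a large cell of $L\Gamma$ centered at $0$, and extend $f$ and $\phi$ periodically. For these data we have equality in \eqref{eq-mass}, with the integrals taken over the cell. The integrand is nonnegative, so \eqref{eq-mass} follows from the compactness principle and Fatou's lemma as $L\to\infty$.

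We may assume that $W\ge0$. Let $\phi=\chi W(\cdot,0)$, where $0\le\chi\le1$ is a smooth cutoff that equals one on $B_R$ and vanishes outside $B_{R+1}$. Take $f$ and $l$ from Lemma \ref{lem-hess}, and set
\[
U_r(x)=r^{-2}(v[f]-l)(rx),\qquad V_r(x)=r^{-2}\big(v[f+r^2\phi(\cdot/r)]-v[f]\big)(rx).
\]
Then $U_r\to\frac12Mx\cdot x$ locally uniformly as $r\to0$, and $U_r+V_r$ is a solution. Each $V_r$ is a difference of two solutions, has boundary values $\phi$, and satisfies $0\le V_r\le\sup W$. So a subsequence converges locally uniformly in $\overline H$ to a function $V$ with $F(M+D^2V)=0$. By \eqref{eq-mass}, $\int V(\cdot,1)\le\int\phi$.

Now $\cM^+(D^2(W-V))\ge0$, and $W-V=0$ on $B_R\times\{0\}$. By \eqref{eq-loc}, $(W-V)(x',1)\le C(R-|x'|)^{-1/2}$ for $|x'|<R$. Therefore
\[
\int_{B_R}W(x',1)\,dx'\le\int_{B_{R+1}}W(x',0)\,dx'+CR^{d-1/2}.
\]
Divide by $|B_R|$ and let $R\to\infty$.
\end{proof}

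\begin{lemma}\label{lem-max}
Assume \eqref{eq-P}. Fix $(S,p)$ and a unit vector $\xi\in\R^d$, and put
\[
h(a,b)=G(S+a\,\xi\otimes\xi,\ p+b\,\xi).
\]
Then $h$ is a viscosity solution of
\begin{equation}\label{eq-max}
h_{aa}+h_bh_{ab}-h_ah_{bb}=0\quad\text{in }\R^2 .
\end{equation}
Whenever a $C^2$ function touches $h$ from above or below, the coefficient matrix of \eqref{eq-max} at its gradient has eigenvalues in $[\lambda,\Lambda]$.
\end{lemma}

\begin{proof}
By duality it is enough to consider test functions that touch from above. After changing $(S,p)$, the contact point is the origin. Let $M$ be the zero of $F$ with blocks $(S,p)$, and subtract $h(0)$ from $h$. Adding an arbitrarily small quadratic term to the test function, we may assume that near $0$
\begin{equation}\label{eq-touch}
h(a,b)\le-Aa-2Bb+Q(a,b),\qquad Q=Q_{11}a^2+2Q_{12}ab+Q_{22}b^2 .
\end{equation}
We must prove that $m:=Q_{11}-2BQ_{12}+AQ_{22}\ge0$.

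For $W=w(s,t)$ with $s=\xi\cdot x'$, we have
\[
F(M+D^2W)=w_{tt}-h(w_{ss},w_{st}).
\]
If $D^2w$ is small, this is at least $Lw-Q(w_{ss},w_{st})$, where $L=\partial_{tt}+2B\partial_{st}+A\partial_{ss}$. Take $D^2w=\pm\sigma P$ with $P\ge0$, use (1), and let $\sigma\to0$. This shows that the eigenvalues of $\left(\begin{smallmatrix}A&B\\B&1\end{smallmatrix}\right)$ lie in $[\lambda,\Lambda]$. The coefficient matrix of \eqref{eq-max} is $\left(\begin{smallmatrix}1&-B\\-B&A\end{smallmatrix}\right)$, which has the same eigenvalues.

Suppose that $m<0$. Put $\omega=\sqrt{A-B^2}>0$, $\zeta=-B+i\omega$, $Z=e^{i(s+\zeta t)}$ and $w_1=\re Z$. Then $LZ=0$, $|\zeta|^2=A$, and
\[
Q(\partial_{ss}w_1,\partial_{st}w_1)=\frac m2e^{-2\omega t}+\re(cZ^2)
\]
for some $c\in\mathbb C$. Since $L(tZ^2)=-4\omega Z^2$, the function
\[
w_2=\frac{m}{16\omega^2}e^{-2\omega t}-\re\frac{c\,tZ^2}{4\omega}
\]
satisfies $Lw_2=Q(\partial_{ss}w_1,\partial_{st}w_1)+\frac{|m|}4e^{-2\omega t}$. Also $|D^2w_1|\le Ce^{-\omega t}$ and $|D^2w_2|\le C(1+t)e^{-2\omega t}$. So for $w=\sigma w_1+\sigma^2w_2$ with $\sigma>0$ small,
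\[
F(M+D^2W)\ge\Big(\frac{|m|}4\sigma^2-C\sigma^3\Big)e^{-2\omega t}\ge0\quad\text{in }H .
\]
But $\av{w(\cdot,t)}=\sigma^2me^{-2\omega t}/(16\omega^2)$ is strictly increasing in $t$. This contradicts Lemma \ref{lem-mean}.
\end{proof}

Equation \eqref{eq-max} says that the graph of $h$ is a maximal surface in the space of symmetric $2\times2$ matrices, with the Lorentzian form given by the determinant. The next argument is an easy case of Calabi's theorem on entire maximal graphs \cite{Ca}, adapted to viscosity solutions.

\begin{proof}[Proof of Proposition \ref{prop-rigid}]
The gradients at which the coefficient matrix of \eqref{eq-max} has eigenvalues in $[\lambda,\Lambda]$ form a compact convex set. Composing the coefficients with the projection onto this set, we obtain a Lipschitz, uniformly elliptic matrix field $\mathsf A$ on $\R^2$ with $\mathsf A_{11}=1$. By Lemma \ref{lem-max}, $\tr(\mathsf A(Dh)D^2h)=0$ in the viscosity sense.

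By \cite[Theorem 12.5]{GT}, in each disc $B_R$ this equation has a solution $\varphi\in C^2(B_R)\cap C(\overline B_R)$ with $\varphi=h$ on $\partial B_R$. We claim that $\varphi=h$. Suppose that $\max(h-\varphi)=2\tau>0$, and put $\varphi_\sigma=\varphi-\sigma e^{ka}$. On the compact set $\{h-\varphi\ge\tau\}\subset B_R$,
\[
\tr(\mathsf A(D\varphi_\sigma)D^2\varphi_\sigma)\le\sigma ke^{ka}(C-k)<0
\]
if $k$ is large. For small $\sigma$, the maximum of $h-\varphi_\sigma$ is attained in this set, which is impossible. So $h\le\varphi$, and similarly $h\ge\varphi$.

Thus $h$ is a classical solution of a linear uniformly elliptic equation in the plane. The $C^{1,\alpha}$ estimate for such equations \cite[Theorem 12.4]{GT} gives
\[
[Dh]_{C^\alpha(B_{R/2})}\le CR^{-1-\alpha}\sup_{B_R}|h| .
\]
Since $h$ is Lipschitz, the right-hand side tends to zero as $R\to\infty$. Hence $h$ is affine.

It follows that $G$ is affine on every line with direction $(\xi\otimes\xi,0)$ or $(0,\xi)$. These directions span the domain of $G$. In a basis formed from them, $G$ is affine in each coordinate separately, so it is a polynomial. A Lipschitz polynomial that vanishes at $0$ is linear. The last assertion follows because $\nu$ was arbitrary.
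\end{proof}

\section{Boundary Data with Small Support}\label{sec-small}

Let $D_\eta=\{x\in D:\dist(x,\partial D)\ge\eta\}$, and let $\cH^s_\infty$ be the $s$-dimensional Hausdorff content.

\begin{prop}\label{prop-small}
Let $\Sigma\subset\partial D$ be compact, with $\nu(\Sigma)\subset\cN_+$. For all $s<n-1$ sufficiently close to $n-1$, the following holds. For every Lipschitz $g:\partial D\to[0,1]$ and every $\eta>0$, there is a Lipschitz function $\widehat g$ with
\[
0\le\widehat g\le g,\qquad\cH^s_\infty(\Sigma\cap\supp\widehat g)\le\eta,\qquad u[\widehat g]\ge u[g]-2\eta\ \text{ in }D_\eta .
\]
\end{prop}

\begin{proof}
It suffices to find, for each point with normal in $\cN_+$, a closed boundary ball around it for which the statement holds. We can then cover $\Sigma$ by finitely many such balls and treat them one after another. So let $0\in\partial D$ and $\nu(0)=e_n\in\cN_+$.

There is a Lipschitz function $\psi$, periodic for a lattice $\Gamma$, with $\av\psi<0<\mu(\psi)=:\mu$. Multiplying $\psi$ by a small positive number, we may assume that $|\psi|\le\frac12$ and that $\rho=1-\psi$ satisfies $\av{\log\rho}>0$. Then $\av{\rho^{-\theta}}<1$ for some $\theta>0$.

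\smallskip
\emph{Step 1: a single frequency.} Choose $T$ with $v[\psi](\cdot,T)\ge\frac34\mu$. There are $r,\e_0>0$ such that
\begin{equation}\label{eq-one}
u[\psi(x'/\e)]\big(z+T\e\nu(z)\big)\ge\mu/2\qquad\text{for }z\in\partial D\cap B_{3r},\ 0<\e\le\e_0 .
\end{equation}
Otherwise \eqref{eq-one} fails along sequences $z_j\to0$ and $\e_j\to0$. By the compactness principle, the solutions rescaled at $z_j$ by $\e_j$ have a subsequence that converges to a horizontal translate of $v[\psi]$, which is a contradiction. We take $r$ so small that $\partial D\cap B_{3r}$ is a Lipschitz graph over $x'$. We fix $\sigma>0$ with $5\sigma(1+C_DT^{1/2})\le\mu/2$.

\smallskip
\emph{Step 2: the product.} For large integers $N$ and $K$, define on $\partial D$
\[
A_k(x)=\eta\prod_{j=0}^{k-1}\rho(KN^jx'),\qquad f_k=g-\eta-A_k,
\]
and put $\e_k=K^{-1}N^{-k}$. Thus $f_0=g-2\eta$ and $f_{k+1}=f_k+A_k\psi(x'/\e_k)$. We claim that, with $\varrho=|x-z|/\e_k$,
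\begin{equation}\label{eq-slow}
|A_k(x)-A_k(z)|\le\sigma A_k(z)(1+\varrho^{1/2}),\qquad|g(x)-g(z)|\le\sigma A_k(z)\varrho^{1/2}
\end{equation}
for all $k$ and all $x,z\in\partial D$. Here $N\ge81$ depends only on $\sigma$ and $\psi$, while $K$ also depends on $g$ and $\eta$.

Indeed, let $L$ be the Lipschitz constant of $\log\rho$. Then
\[
\Big|\log\frac{A_k(x)}{A_k(z)}\Big|\le\omega:=\sum_{i\ge1}\min\{\log3,\ LN^{-i}\varrho\}.
\]
If $\varrho\le N^{1/2}$, then $\omega\le2LN^{-1/2}$. If $\varrho>N^{1/2}$, then
\[
e^\omega\le e^{2L}\varrho^{\log3/\log N}\le e^{2L}N^{-1/8}\varrho^{1/2}.
\]
This proves the first inequality for large $N$. The second holds for large $K$, because $g\in C^{1/2}$, $A_k\ge\eta2^{-k}$ and $\e_k^{1/2}\le K^{-1/2}2^{-k}$.

By \eqref{eq-slow}, on $\partial D$ we have
\begin{align*}
f_k(x)&\le f_k(z)+2\sigma A_k(z)(1+\varrho^{1/2}),\\
f_{k+1}(x)&\ge f_k(z)+A_k(z)\psi(x'/\e_k)-3\sigma A_k(z)(1+\varrho^{1/2}).
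\end{align*}
Take $K\ge1/\e_0$. Then \eqref{eq-stab}, \eqref{eq-one} and the choice of $\sigma$ give
\begin{equation}\label{eq-step}
u[f_k]\le u[f_{k+1}]\quad\text{at }z+T\e_k\nu(z),\qquad z\in\partial D\cap B_{3r}.
\end{equation}

\smallskip
\emph{Step 3: comparison.} Let $0\le\chi\le1$ be a Lipschitz function that vanishes on $B_{3r/2}$ and equals one outside $B_{2r}$. For an integer $m$ to be chosen, put $\widehat g=\max\{f_m,\chi g\}$. Then $0\le\widehat g\le g$, and $\widehat g=g$ outside $B_{2r}$. We show by downward induction on $k$ that
\[
u[\widehat g]\ge u[f_k]\quad\text{in }D_{T\e_k},\qquad 0\le k\le m .
\]
This is clear for $k=m$. Assume it for $k+1$. A point $x\in\partial D_{T\e_k}$ has the form $z+T\e_k\nu(z)$ with $z\in\partial D$. If $z\in B_{3r}$, the inequality at $x$ follows from \eqref{eq-step} and the induction hypothesis. If $z\notin B_{3r}$, then $\widehat g=g$ on $\partial D\cap B_r(z)$. So by \eqref{eq-stab}, for large $K$,
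\[
u[\widehat g](x)\ge u[g](x)-C_D\big(T/(Kr)\big)^{1/2}\ge u[g](x)-\eta\ge u[f_k](x).
\]
The comparison principle completes the induction. If also $K\ge T/\eta$, the case $k=0$ gives $u[\widehat g]\ge u[g]-2\eta$ in $D_\eta$. The choice of $K$ does not depend on $m$.

\smallskip
\emph{Step 4: the support.} We have $\overline B_r\cap\supp\widehat g\subset\{A_m\le1\}$. Divide a cell of $\Gamma$ into $N^d$ congruent cells, and let $\rho_1,\dots,\rho_{N^d}$ be the minima of $\rho$ on their closures. We may take $N$ so large that $\tau:=N^{-d}\sum_i\rho_i^{-\theta}<1$. After $m$ such subdivisions, the cells are labeled by strings $(i_0,\dots,i_{m-1})$. If $Kx'$ lies in such a cell modulo $\Gamma$, then $A_m(x)\ge\eta\prod_j\rho_{i_j}$. By Chebyshev's inequality, at most $\eta^{-\theta}(\tau N^d)^m$ strings satisfy $\eta\prod_j\rho_{i_j}\le1$. Consequently
\[
\cH^s_\infty(\overline B_r\cap\supp\widehat g)\le C(K,\eta)\,(\tau N^{d-s})^m .
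\]
For every $s\in(0,d)$ with $\tau N^{d-s}<1$, this tends to zero as $m\to\infty$. That range of $s$ does not depend on $g$ or $\eta$.
\end{proof}

\section{Tails above the Mean}\label{sec-sign}

Throughout this section $\cN_-=\emptyset$, so that $\mu_\nu(\psi)\ge\av\psi$ for all $\nu$ and $\psi$. We want an analogue of this inequality near a curved boundary. Let $Q_0=[-\frac12,\frac12]^d$. For a cube $Q$, we denote its side by $\ell_Q$, its concentric dilates by $aQ$, and the average over it by $\av{\,\cdot\,}_Q$.

\begin{lemma}\label{lem-window}
If $w$ is a continuous supersolution in $Q_0\times[0,1]$ and $0<h<1$, then
\[
\av{w(\cdot,0)}_{Q_0}\le\max_{Q_0}w(\cdot,h)+Ch^{1/3}\osc w .
\]
\end{lemma}

\begin{proof}
We may assume that $0\le w\le1$ and that $h$ is small. Put $\eta=h^{1/3}$. Let $0\le\chi\le1$ be a cutoff that vanishes within distance $\eta$ of $\partial Q_0$ and equals one at distance at least $2\eta$. Let $\psi$ be the $\Z^d$-periodic extension of $\chi w(\cdot,0)$, and let $x'\in Q_0$.

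If $\dist(x',\partial Q_0)\ge\eta/2$, apply \eqref{eq-loc} to $v[\psi]-w$ in the half-ball of radius $\eta/2$ centered at $(x',0)$. Otherwise, apply it to $v[\psi]$ in that half-ball. In both cases $v[\psi](x',h)\le w(x',h)+C(h/\eta)^{1/2}$. By \eqref{eq-tail},
\[
\av{w(\cdot,0)}_{Q_0}-C\eta\le\av\psi\le\mu(\psi)\le\max_{Q_0}w(\cdot,h)+Ch^{1/3}.\qedhere
\]
\end{proof}

The next lemma lets us trade a source in a small interior ball for a gain on the boundary.

\begin{lemma}\label{lem-bump}
There is $\kappa>0$ with the following property. For $x_0=(0,t_0)$ with $\frac12\le t_0\le2$, and for $0<\rho\le\frac14$, there is $b\in C(\overline H)$ that vanishes outside $B_8$ and satisfies
\[
|b|\le C,\qquad b(\cdot,0)\ge0,\qquad\int b(x',0)\,dx'\ge c\rho^\kappa .
\]
Locally in $H$, $b$ is the minimum of at most two $C^2$ functions $\beta$ with $\cM^+(D^2\beta)\le\mathbf 1_{B_\rho(x_0)}$.
\end{lemma}

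\begin{proof}
Let $\phi$ be smooth, with $\mathbf 1_{B_{\rho/2}(x_0)}\le\phi\le\mathbf 1_{B_\rho(x_0)}$. Solve $\cM^+(D^2b_1)=\phi$ in $B_8^+$ with zero boundary values. Then $-C\le b_1\le0$. Comparison with a paraboloid gives $b_1\le-c\rho^2$ in $B_{\rho/4}(x_0)$. Next compare with a negative multiple of $|x-x_0|^{-a}-2^a$ in $B_{1/2}(x_0)\setminus B_{\rho/4}(x_0)$, where $a=n\Lambda/\lambda$. This gives $b_1\le-c\rho^\kappa$ in $B_{1/4}(x_0)$, with $\kappa=2+a$. The strong maximum principle and Hopf's lemma then give $b_1\le-c\rho^\kappa t$ in $B_5^+$.

Let $b_2$ solve $\cM^+(D^2b_2)=0$ in $B_8^+$. We choose its boundary values continuous, between $0$ and $1$, equal to one where $|x|\le1$ or $|x|\ge7$, and equal to zero where $2\le|x|\le6$. Then $b_2\le Ct$ on $H\cap\partial B_4$.

For a small $c'>0$, the function $\beta=b_1+c'\rho^\kappa b_2$ is negative on $H\cap\partial B_4$, positive near $\overline H\cap\partial B_8$, and nonnegative for $t=0$. It satisfies $\cM^+(D^2\beta)\le\phi$. Define $b=\beta$ in $B_4$, $b=\min\{\beta,0\}$ in $B_8\setminus B_4$, and $b=0$ elsewhere.
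\end{proof}

\begin{lemma}\label{lem-square}
There is $q\ge2$, depending only on $n,\lambda,\Lambda$, with the following property. Let $0\le u\le1$ be a solution that is continuous in $2Q_0\times[0,2]$, and let $m\ge5$. For each dyadic cube $I\subset Q_0$ with $2^{-2m}\le\ell_I\le2^{-m}$, choose a point $x_I\in I\times[\ell_I/2,2\ell_I]$. Then
\[
\sum_I|I|\,\big(\ell_I|Du(x_I)|\big)^q\le C,
\]
where $C$ does not depend on $m$.
\end{lemma}

\begin{proof}
Put $a_I=\ell_I|Du(x_I)|\le C$, and discard the cubes with $a_I=0$. By the $C^{1,\alpha}$ estimate, $|Du|\ge a_I/(2\ell_I)$ in the ball $B_I$ with center $x_I$ and radius $\rho_I\ell_I$, where $\rho_I=c\,a_I^{1/\alpha}\le\frac14$. These balls have bounded overlap. By (1) and (2), the function $w=u-u^2/4$ satisfies
\[
F(D^2w)\le-\frac\lambda2|Du|^2\le-c_1\sum_Ia_I^2\ell_I^{-2}\mathbf 1_{B_I}
\]
in the viscosity sense.

Let $b_I$ be the function of Lemma \ref{lem-bump} for $\rho=\rho_I$, dilated by $\ell_I$ and translated so that $x_0$ becomes $x_I$. Set
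\[
W=w+c_1\sum_Ia_I^2b_I .
\]
Then $W$ is a supersolution. Indeed, at a point where a test function touches $W$ from below, we replace each $b_I$ by a $C^2$ branch that is active there, and use $F(M+M')\le F(M)+\cM^+(M')$.

For each size of cube, the supports of the $b_I$ have bounded overlap, so $\osc W\le Cm$. On the level $t=8\cdot2^{-m}$ we have $W=w\le1$. Apply Lemma \ref{lem-window}, rescaled to $2Q_0\times[0,2]$. It gives
\[
c\sum_I|I|\,a_I^2\rho_I^\kappa\le\int_{2Q_0}W(x',0)\,dx'\le2^d\big(1+Cm2^{-m/3}\big)\le C .
\]
This is the assertion, with $q=2+\kappa/\alpha$.
\end{proof}

Now fix a chart in which $D$ is given by $x_n>\gamma(x')$, with $\gamma\in C^2$ and $|D\gamma|\le1$. For the rest of this section we use the coordinates $(x',t)$, where $t=x_n-\gamma(x')$. All cubes are small and lie in a fixed compact part of the chart. Constants may depend on $D$.

\begin{prop}\label{prop-curved}
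There is a constant $C$ such that for each $h\in(0,1)$ there is $\ell_0>0$ with the following property. If $\ell_Q=2^{-j_0}\le\ell_0$ with $j_0$ an integer, and $0\le u\le1$ is a solution in $C(\overline D)$, then
\[
\av{u(\cdot,0)}_Q\le\max_Qu(\cdot,h\ell_Q)+Ch^{1/3}.
\]
\end{prop}

\begin{proof}
Let $P$ be a cube with center $z'$ and side $R$, and let $t'>0$. Define affine coordinates $(x',s)$ by
\[
x_n=\gamma(z')+D\gamma(z')\cdot(x'-z')+t'+s .
\]
Over $2P$ we have $|t-t'-s|\le C_1R^2$. In these coordinates, \eqref{eq-F} becomes an equation of the same type with uniformly controlled ellipticity constants. Its tails in $\{s>0\}$ are tails of $F$ in a tilted half-space. So Lemmas \ref{lem-window} and \ref{lem-square} apply to it. We draw two conclusions.

First, suppose that $0<\sigma<1$ and $R^{3/2}\le t'<\sigma R$. Apply Lemma \ref{lem-window} in $P\times\{0\le s\le R\}$, at the level $s=\sigma R-t'$. Since $|Du|\le C/t$, returning to the coordinate $t$ costs at most $CR^2/t'$. Hence
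\begin{equation}\label{eq-block}
\av{u(\cdot,t')}_P\le\max_Pu(\cdot,\sigma R)+C\sigma^{1/3}+CR^{1/2}.
\end{equation}

Second, for each dyadic subcube $I$ of $Q$, put $a_I=\ell_I\max_{x'\in I}|Du|(x',\ell_I)$. Let $J\ge j_0$ and $m=\lfloor J/10\rfloor$. For each dyadic subcube $P$ of side $R=2^{-J}$, apply Lemma \ref{lem-square}, rescaled to $2P\times\{0\le s\le2R\}$ with $t'=C_1R^2$. The cubes $I$ in that lemma have $\ell_I\ge R^{6/5}$. So if $j_0$ is large, the points that realize $a_I$ satisfy $\ell_I/2\le s\le2\ell_I$, as required. Sum over $P$ and choose the best of the $m+1$ sizes. We find $j\in[J+m,J+2m]$ such that
\begin{equation}\label{eq-good}
\sum_{I\subset Q,\ \ell_I=2^{-j}}|I|\,a_I^q\le\frac{C|Q|}{j}.
\end{equation}

Starting from $j_0$, let $j_{k+1}$ be the index given by \eqref{eq-good} for $J=j_k$. For large $j_0$ we have $\frac{21}{20}j_k\le j_{k+1}\le\frac65j_k$. Put
\[
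t_k=2^{-j_k},\qquad\theta=\frac1{2(d+q)},\qquad R_k=\frac{t_k}{\sigma_k},
\]
where $\sigma_k$ is the power of $2$ in $(\frac12j_k^{-\theta},j_k^{-\theta}]$. If $j_0$ is large, then $R_k\le\ell_Q$ and $R_k^{3/2}\le t_{k+1}<t_k$ for all $k\ge1$.

For a dyadic subcube $P$ of side $R_k$, the oscillation of $u(\cdot,t_k)$ on $P$ is at most $C\sigma_k^{-1}\max a_I$, where $I$ ranges over the dyadic subcubes of $P$ of side $t_k$. By \eqref{eq-good} and H\"older's inequality, the average of this oscillation over all such $P$ is at most
\[
C\sigma_k^{-1}\big(\sigma_k^{-d}j_k^{-1}\big)^{1/q}\le Cj_k^{-1/(2q)}.
\]
Apply \eqref{eq-block} to each $P$, with $\sigma=\sigma_k$ and $t'=t_{k+1}$, and average over $P$. We obtain
\[
\av{u(\cdot,t_{k+1})}_Q\le\av{u(\cdot,t_k)}_Q+Cj_k^{-\theta/3}\qquad(k\ge1).
\]
The errors form a geometric series, and $u$ is continuous up to the boundary. Hence $\av{u(\cdot,0)}_Q\le\av{u(\cdot,t_1)}_Q+Cj_0^{-\theta/3}$. Finally, $\ell_Q^{3/2}\le t_1<h\ell_Q$ if $\ell_Q$ is small. One more application of \eqref{eq-block}, with $P=Q$, $\sigma=h$ and $t'=t_1$, proves the proposition for $\ell_0$ small enough.
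\end{proof}

\section{Proof of the Main Theorems}\label{sec-proof}

\begin{proof}[Proof of Theorem \ref{thm-1}]
Let $w[g]$ be the bounded solution of $F(D^2w,y)=0$ in $H_\nu$ with boundary values $g$. Bounded solutions in half-spaces obey the comparison principle \cite[Lemma 2.9]{F}. They satisfy both Pucci inequalities, so Lemma \ref{lem-barrier} applies to them.

If every $F(\cdot,y)$ is linear, the normalization of Section \ref{sec-half} turns the equation into a linear one with Lipschitz coefficients. Then $w[g]$ and $\overline g$ are linear in $g$. If the coefficients are constant, then $\overline g=\av g$ by \cite[Section 4]{LY}. It remains to prove that linearity of $g\mapsto\overline g$ implies linearity of each $F(\cdot,z)$.

So suppose that $\overline g=\int g\,d\pi$ for a probability measure $\pi$ on $\R^n/\Z^n$. This measure has full support. Indeed, let $g\ge0$ and $g\not\equiv0$. Every translate of $\partial H_\nu$ is dense modulo $\Z^n$. By compactness of the torus, all balls in $\partial H_\nu$ of some fixed radius meet $\{g\ge\frac12\max g\}$. Lemma \ref{lem-barrier} and the Harnack inequality give $w[g]\ge c>0$ on $\{y\cdot\nu=1\}$, so $\overline g>0$.

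We may assume that $\nu_n\ne0$. A continuous $\Z^d$-periodic function $\psi(y')$ is then a periodic function on $\partial H_\nu$. Let $\tau_\psi(z)$ be its tail for the frozen operator $F(\cdot,z)$. By Lemma \ref{lem-tail}, $\tau_\psi$ is continuous and periodic. For continuous periodic $\chi\ge0$ and integers $K$, put $g_K(y)=\chi(y)\psi(Ky')$. We claim that
\begin{equation}\label{eq-freeze}
\overline{g_K}\to\overline{\chi\tau_\psi}\quad\text{as }K\to\infty .
\end{equation}

Take any points $z_K\in\partial H_\nu$. Along a subsequence, $z_K\to z$ modulo $\Z^n$ and $Kz_K'\to c$ modulo $\Z^d$. By the compactness principle, $w[g_K](z_K+x/K)$ converges to the bounded solution of $F(D^2v,z)=0$ with boundary values $\chi(z)\psi(x'+c)$. With \eqref{eq-tail}, this gives for each $T>0$
\[
\limsup_{K\to\infty}\ \sup_{z\in\partial H_\nu}\big|w[g_K](z+T\nu/K)-\chi(z)\tau_\psi(z)\big|\le C/T .
\]
Also $w[\chi\tau_\psi](z+T\nu/K)\to\chi(z)\tau_\psi(z)$ uniformly in $z$. Comparing the two solutions in $\{y\cdot\nu>T/K\}$ and letting $T\to\infty$, we obtain \eqref{eq-freeze}.

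By \eqref{eq-freeze}, $\int\chi\tau_\psi\,d\pi$ is additive in $\psi$ for every $\chi\ge0$. Since $\pi$ has full support, $\psi\mapsto\tau_\psi(z)$ is additive for every $z$. This functional is also positive and translation invariant, and $\tau_1=1$. Hence $\tau_\psi(z)=\av\psi$, and Proposition \ref{prop-rigid} shows that $F(\cdot,z)$ is linear.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-2}]
Choose a point in the given open set. By Proposition \ref{prop-rigid}, its normal lies in $\cN_+\cup\cN_-$. By duality we may assume that it lies in $\cN_+$. Let $\Sigma$ be a small closed boundary ball around this point, contained in the open set, with $\nu(\Sigma)\subset\cN_+$. Take a nonzero Lipschitz function $0\le g_0\le1$ supported in $\Sigma$, and a point $x_*\in D$. Then $u[g_0](x_*)>0$.

Choose $0<\eta_k\le\dist(x_*,\partial D)$ with $2\sum_k\eta_k<u[g_0](x_*)$. Obtain $g_k$ from $g_{k-1}$ by Proposition \ref{prop-small}, with $\eta=\eta_k$ and a fixed $s<n-1$. The solutions $u[g_k]$ decrease locally uniformly to a solution $u\ge0$ with $u(x_*)>0$.

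The supports of the $g_k$ are compact and nested, and their intersection $E$ satisfies $\cH^s_\infty(E)=0$. Hence $E$ has dimension at most $s$, and $\cH^{n-1}(\supp g_k)\to0$. If $z\in\partial D\setminus E$, then $g_k(z)=0$ for some $k$. Since $0\le u\le u[g_k]$, the function $u$ tends to zero at $z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-3}]
\emph{Suppose that (b) fails.} Then $F$ is not linear. By Lemma \ref{lem-tail} and Proposition \ref{prop-rigid}, the nonempty open sets $\cN_+$ and $\cN_-$ cover $S^{n-1}$. They intersect because the sphere is connected. The normal map of $\partial D$ is continuous and onto, so $\{z:\nu(z)\in\cN_+\cap\cN_-\}$ is nonempty and open. Let $\Sigma$ be a compact subset of it. Fix $s<n-1$ for which Proposition \ref{prop-small} holds on $\Sigma$ for both $F$ and $\widetilde F$.

Starting from $g_0=\frac12$ and a small $\eta_1\le\frac12$, we construct Lipschitz functions $0\le g_k\le1$. For odd $k$, we apply the proposition to $F$ and $g_{k-1}$. For even $k$, we apply it to $\widetilde F$ and $1-g_{k-1}$, and call the result $1-g_k$. In both cases we use $\eta=\eta_k$. Thus
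\[
|u[g_k]-u[g_{k-1}]|\le2\eta_k\quad\text{in }D_{\eta_k},
\]
and there is a set $Z_k$ with $\cH^s_\infty(Z_k)\le\eta_k$ such that, on $\Sigma\setminus Z_k$, we have $g_k=0$ for odd $k$ and $g_k=1$ for even $k$. We then choose $0<t_k\le\eta_k$ such that
\[
|u[g_k](z+t_k\nu(z))-g_k(z)|\le2^{-k}\quad\text{for all }z\in\partial D,
\]
and put $\eta_{k+1}=t_k/2$.

The $u[g_k]$ converge locally uniformly to a solution $0\le u\le1$, and
\[
|u(z+t_k\nu(z))-g_k(z)|\le2^{-k}+2\sum_{j>k}\eta_j\le3\cdot2^{-k}.
\]
So \eqref{eq-osc} holds on $\Sigma\setminus\limsup_kZ_k$. Since $\sum_k\eta_k<\infty$, the exceptional set has zero $s$-dimensional content. Taking $\Sigma$ of positive measure, we see that (a) fails.

\smallskip
\emph{Suppose that (b) holds.} By duality we may assume that $\cN_-=\emptyset$. Let $0\le u\le1$ be a solution in $D$. We work in the coordinates $(x',t)$ of Proposition \ref{prop-curved}, and put
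\[
a(x')=\liminf_{t\to0}u(x',t),\qquad b(x')=\limsup_{t\to0}u(x',t).
\]

\emph{Step 1: blow-ups.} The functions $U_r(z',t)=u(x'+rz',rt)$ are bounded and locally uniformly Lipschitz in $H$. Their limits as $r\to0$ solve a uniformly elliptic equation. We claim that for almost every $x'$, every such limit $U$ satisfies
\begin{equation}\label{eq-blow}
a(x')\le U\le b(x').
\end{equation}
For rational $c$ and integers $k$, let $E_{c,k}$ be the set of $x'$ such that $u(x',t)\le c$ for all $t<1/k$. Almost every $x'$ is a density point of each $E_{c,k}$ that contains it. For such $x'$ and $c>b(x')$, we have $x'\in E_{c,k}$ for some $k$. The rescalings of this set become dense in $\R^d$, so $U\le c$. The lower bound is proved in the same way.

Call $x'$ good if \eqref{eq-blow} holds for all limits $U$. If $x'$ is good and $a(x')=b(x')$, then $u$ has a nontangential limit at $x'$. At any good point, choose $r_j\to0$ with $u(x',r_j)\to b(x')$. The strong maximum principle shows that $U_{r_j}\to b(x')$ locally uniformly in $H$. This remains true if each $r_j$ is replaced by a comparable power of $2$. The same holds for $a(x')$ along another sequence.

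\emph{Step 2: a stopping argument.} Suppose that $a<b$ on a set of positive measure. Then there are numbers $0<\alpha_0<\beta_0<1$ and a set $A$ of good points, of positive measure, on which $a<\alpha_0<\beta_0<b$. Let $\eta,h>0$ be small. Apply Step 1 at a point of $A$ that is a density point of $A$. We find a cube $Q$, whose side is a power of $2$ smaller than the number $\ell_0$ of Proposition \ref{prop-curved}, such that
\[
|Q\setminus A|\le\eta|Q|,\qquad u<\alpha_0\ \text{ on }Q\times\{h\ell_Q\}.
\]
Again by Step 1, each point of $A$ is the center of arbitrarily small cubes $P$ with $u>\beta_0$ on $P\times\{h\ell_P\}$. Vitali's covering theorem gives finitely many such cubes $P_i$ for which the cubes $(1+\eta)P_i$ are disjoint, lie in $Q$, and cover $Q$ up to measure $2\eta|Q|$.

Let $g$ be continuous on $\partial D$, with $0\le g\le\beta_0$, equal to $\beta_0$ over each $(1-2\eta)P_i$, and equal to zero except over the cubes $(1-\eta)P_i$. Let $\Omega$ be the part of $D$ outside the closed boxes $P_i\times[0,h\ell_{P_i}]$. We compare $u[g]$ and $u$ on $\partial\Omega$.
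\begin{itemize}
\item On the top of each box, $u[g]\le\beta_0<u$.
\item On $\partial\Omega\cap\partial D$, we have $g=0$, while $u\ge0$ in $D$.
\item The function $g$ vanishes within distance $\eta\ell_{P_i}/2$ of $\partial P_i$. By \eqref{eq-stab}, $u[g]\le C(h/\eta)^{1/2}$ on the sides of each box.
\end{itemize}
Hence $u[g]\le u+C(h/\eta)^{1/2}$ in $\Omega$, and in particular on $Q\times\{h\ell_Q\}$. Proposition \ref{prop-curved}, applied to $u[g]$, now gives
\[
\beta_0(1-C\eta)\le\av g_Q\le\alpha_0+C(h/\eta)^{1/2}+Ch^{1/3}.
\]
Letting $h\to0$ and then $\eta\to0$, we get $\beta_0\le\alpha_0$, a contradiction. So $a=b$ almost everywhere, and (a) holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-odd}]
Here $\widetilde F=F$, so $\cN_+=\cN_-$. By Proposition \ref{prop-rigid}, both sets equal $S^{n-1}$. Apply Theorem \ref{thm-3} with $\Sigma=\partial D$.
\end{proof}

We close with an equation whose Fatou property does not come from a linear inequality.

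\begin{example}\label{ex}
Let $n=2$, $0<\sigma\le1$, and
\[
F(M)=\tr M+\tfrac14\big(|M_{12}|-\sigma|M_{11}-M_{22}|\big).
\]
The four matrices $\pm\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)+\frac\sigma4I$ and $\pm\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)-\frac18I$ are zeros of $F$, and $0$ is an interior point of their convex hull. So no inequality $\tr(AD^2u)\le0$ with a constant matrix $A\ne0$ holds for all solutions. We show that nevertheless $\cN_-=\emptyset$ when $\sigma$ is small.

In the plane, solutions satisfy interior $C^{2,\alpha}$ estimates \cite{N}. If $v_{12}\equiv0$ in a disc, then $v=\phi_1(x_1)+\phi_2(x_2)$, and the equation forces $\phi_1''$ and $\phi_2''$ to be constant. By compactness, for every $\delta>0$ there is $C_\delta$, independent of $\sigma$, such that all solutions in $B_1$ satisfy
\[
\osc_{B_{1/2}}D^2v\le\delta\int_{B_{3/4}}|D^2v|+C_\delta\int_{B_{3/4}}|v_{12}| .
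\]

Let $v$ be a bounded periodic solution in $H_\nu$, and write $t=x\cdot\nu$. After a small translation in the direction $\nu$, we may assume by \eqref{eq-tail} that $|D^2v|\le C(1+t)^{-3}$. For a periodic function $f$, put $\mathcal I(f)=\int_0^\infty t\,\av{f(\cdot,t)}\,dt$. Use the last estimate in each disc $B_t(x)$ to compare $D^2v(x)$ with $D^2v(x+\frac t2\nu)$, and integrate. We get
\[
\mathcal I(|D^2v|)\le\big(\tfrac49+C\delta\big)\mathcal I(|D^2v|)+CC_\delta\,\mathcal I(|v_{12}|).
\]
Hence $\mathcal I(|D^2v|)\le C\,\mathcal I(|v_{12}|)$, with $C$ independent of $\nu$, $\sigma$ and the period. Two integrations by parts now give
\[
\mu_\nu(v(\cdot,0))-\av{v(\cdot,0)}=-\mathcal I(\Delta v)=\tfrac14\,\mathcal I\big(|v_{12}|-\sigma|v_{11}-v_{22}|\big)\ge0
\]
for small $\sigma$. Letting the translation tend to zero, we conclude that $\cN_-=\emptyset$. By Theorem \ref{thm-3}, every bounded solution in $D$ has nontangential limits almost everywhere. By Theorem \ref{thm-2}, these limits do not determine the solution.
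\end{example}

\end{document}
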